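\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Problem}[Theorem]{Problem}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
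\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title{Dilated minors and the local ghost conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a prime $p\ge5$ and a Serre weight $\Sym^a\otimes\det^b$ with
$1\le a\le p-4$, the local ghost conjecture of Liu, Truong, Xiao and Zhao
predicts every slope of $U_p$, at every point of weight space. They proved it
for $p\ge11$ and $2\le a\le p-5$. We prove it for all $p\ge5$ and all
$1\le a\le p-4$, and for modules of any multiplicity. The matrix of $U_p$ has
the degree pattern of a dilated determinant, and the divisor method used by Han
for dilated Hankel determinants evaluates its leading minors: up to units, they
are the coefficients of the ghost series. A biorthogonal reduction, whose
transition matrices have only simple poles in the weight, then leads from these
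minors to the slopes.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $p$ be a prime, let $N$ be prime to $p$, and let $v$ be the valuation of
$\CC_p$ with $v(p)=1$. The \emph{slopes} of a space of modular forms of level
$\Gamma_0(Np)$ are the valuations of the eigenvalues of $U_p$. For
overconvergent forms they are read off the Newton polygon of a Fredholm series
that varies analytically with the weight \cite{Coleman}. Buzzard
\cite{Buzzard} conjectured an algorithm for the classical slopes, and Buzzard
and Calegari \cite{BC} a closed formula for $p=2$, $N=1$. Bergdall and Pollack
\cite{BP1,BP2} brought these predictions together in their \emph{ghost
conjecture}, which replaces the Fredholm series by a series built from
dimensions alone. Liu, Truong, Xiao and Zhao \cite{LTXZ1} isolated the local
statement behind it, in the following setting.

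From now on $p\ge5$. Let $\OO$ be the ring of integers of a finite extension of
$\QQ_p(\sqrt p)$, with residue field $\FF$, and put $K=\GL_2(\ZZ_p)$.

\begin{Definition}\label{def:module}
Let $\sigma=\Sym^a\FF^2\otimes\det^b$ with $1\le a\le p-4$. A \emph{module of
type $\sigma$ and multiplicity $m$} is a direct sum $H$ of $m$ copies of the
projective cover of $\sigma$ as a right $\OO[[K]]$-module, together with an
extension of the action of $K$ to a continuous action of $\GL_2(\QQ_p)$, in
which the scalar matrix $p$ acts by an element of $\OO^\times$.
\end{Definition}

Fix a character $\varepsilon$ of the diagonal torus of $\GL_2(\FF_p)$ that
agrees with $\sigma$ on the centre. The pair $(H,\varepsilon)$ has spaces of
overconvergent forms, on which $U_p$ has a Fredholm series
$C(w,\tau)\in\OO[[w,\tau]]$ (Section~\ref{sec:prelim}). The weight $k$ is the
point $w_k=\exp(p(k-2))-1$. For $k\ge2$ in one residue class modulo $p-1$ there
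are classical forms both of Iwahori level and of level $K$; let
$m\,d_k^{\rm Iw}$ and $m\,d_k^{\rm ur}$ be their dimensions. The \emph{ghost
series} is
\begin{equation}\label{eq:ghost}
G(w,\tau)=\sum_{c\ge0}g_c(w)\,\tau^c,\qquad
g_c(w)=\prod_k(w-w_k)^{\max(0,\ \min(c-d_k^{\rm ur},\ d_k^{\rm Iw}-d_k^{\rm ur}-c))}.
\end{equation}

\medskip
\noindent\emph{Results.}

\begin{Theorem}\label{thm:main}
Let $p\ge5$, $1\le a\le p-4$ and $m\ge1$. For every $w\in\CC_p$ with $v(w)>0$,
the series $C(w,\tau)$ and $G(w,\tau)^m$ have the same Newton polygon.
\end{Theorem}

The case $m=1$ is the \emph{local ghost conjecture} of \cite{LTXZ1}. It rests
on a determinant evaluation, which shows that the ghost coefficients are minors
of the operator itself.

\begin{Theorem}\label{thm:minors}
On the disc $v(w)\ge1$, the leading principal minor of order $mc$ of $U_p$ in
the power basis is $g_c(w)^m$ times an analytic function of constant absolute
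value $1$.
\end{Theorem}

\medskip
\noindent\emph{Earlier work.}
Liu, Truong, Xiao and Zhao \cite{LTXZ2} proved Theorem~\ref{thm:main} for
$p\ge11$, $2\le a\le p-5$ and $m=1$. They reached the modules of higher
multiplicity that arise from automorphic forms through the $p$-adic local
Langlands correspondence. The cases $a=1$, $a=p-4$ and the primes $5$ and $7$
are left open there. Wang \cite{Wang} has since treated the tr\`es ramifi\'e
case, which lies outside the range $1\le a\le p-4$. Our proof uses neither of
these theorems, and no $p$-adic Langlands correspondence.

Several ingredients come from these authors. The power basis, the ghost duality
and the drop in rank at classical weights are in \cite{LTXZ1,LTXZ2}; see also
Truong's computations \cite{Truong}. Our degree bound is a form of the halo
estimate of Liu, Wan and Xiao \cite{LWX}, and the use of an Atkin--Lehner
involution to show that such a bound is attained also follows
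\cite{LWX,LTXZ2}. A triangular factorisation of $U_p$ was first used by Buzzard
and Calegari \cite{BC}, for $p=2$ in weight $0$. For $p=2$, $N=1$ and negative
weights divisible by $12$, the leading minors are evaluated in \cite{Note}.

\medskip
\noindent\emph{Methods.}
Han \cite{Han} evaluates dilated determinants $\det(a_{2i+j})$ by a
\emph{divisor method}: he bounds the degree in a parameter, finds that many
zeros at the values where the rank drops, and fixes the constant at one more
value. We apply this to $U_p$, with the weight as parameter. After a column
reduction, the entry in degrees $(n,n')$ is, modulo $p$, a polynomial of degree
at most $n-\lfloor n'/p\rfloor$, so the rows are dilated by a factor $p$
relative to the columns. The same count bounds the transition matrices of the
biorthogonal reduction of $U_p$.

The remaining step is specific to slopes. Where \cite{LTXZ2} estimates all
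minors, whose zeros have high order, we estimate only four matrices with simple
poles. At a pole, the Atkin--Lehner involution expresses each entry through
entries nearer the diagonal, and this gives an induction.

\medskip
\noindent\emph{Organisation.}
Section~\ref{sec:prelim} describes the matrix of $U_p$ and the ghost series.
Section~\ref{sec:cut} sets up the reduction and finds its poles.
Section~\ref{sec:minors} proves Theorem~\ref{thm:minors},
Section~\ref{sec:factors} bounds the triangular factors, and
Section~\ref{sec:slopes} proves Theorem~\ref{thm:main}.
Section~\ref{sec:concl} discusses modular forms and what remains open.

\section{Preliminaries}\label{sec:prelim}

\noindent\emph{Conventions.}
We write $(y)_n$ and $[y]_n$ for the rising and falling factorials, $\omega$
for the Teichm\"uller character, and $\DD$ for the closed unit disc of $\CC_p$.
The Gauss valuation of meromorphic functions on $\DD$ is $v_0$, and $f\doteq g$
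means that $f/g$ is a unit of $\OO\langle x\rangle$. Matrices are made of
$m\times m$ blocks. An \emph{entry} is such a block, and its valuation is the
least valuation of its coefficients. Rank and determinant have their usual
meaning.

\subsection{The matrix of $U_p$}

Let $I\subset K$ be the Iwahori subgroup, $I_1$ its pro-$p$ radical and $T$ the
group of diagonal Teichm\"uller matrices. For $v(w)\ge1$ write $1+w=\exp(ps)$
with $s\in\DD$, so that the weight $k$ is $s=k-2$. The group $I$ acts on
$\OO\langle s,z\rangle[1/p]$ by
$$
f\big|\sm\alpha\beta\gamma\delta
=\varepsilon(\bar\alpha,\bar\delta)
\Bigl(\frac{\gamma z+\delta}{\omega(\bar\delta)}\Bigr)^{s}
f\Bigl(\frac{\alpha z+\beta}{\gamma z+\delta}\Bigr).
$$
The matrices $v_j=\sm p0{jp}1$ act by the same formula without the character. A
\emph{form} is a continuous $I$-equivariant $\OO$-linear map $\varphi$ from $H$
to this space, and $(U_p\varphi)(y)=\sum_{j=0}^{p-1}\varphi(yv_j^{-1})|v_j$.
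The operator $U_p$ is compact, and $\det(1-\tau U_p)$ is the restriction to
$v(w)\ge1$ of a series $C(w,\tau)\in\OO[[w,\tau]]$ \cite{LTXZ1,LWX}.

Realise $\sigma$ on polynomials of degree at most $a$, and let $\chi_0,\chi_1$
be the characters of $T$ on $1$ and on $z^a$. They are distinct, and are
exchanged by $\Pi=\sm01p0$. The principal series of $\GL_2(\FF_p)$ induced from
$\chi$ has $\sigma$ as a constituent once if $\chi\in\{\chi_0,\chi_1\}$, and
not at all otherwise. By Frobenius reciprocity and Nakayama's lemma, $H$ is
therefore free over $\OO[[I_1]]$, with a basis made of $m$ eigenvectors for
$\chi_0$ and their translates by $\Pi$. We call these vectors of \emph{type}
$0$ and $1$.

A form is given by its values on this basis. A value of type $\iota$ may
involve the powers $z^n$ on which $T$ acts by $\chi_\iota$, and these $n$ fill
one class modulo $p-1$. List the exponents of both types as $n_1<n_2<\cdots$,
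with types $\iota_1,\iota_2,\dots$. The types alternate, $0\le n_1<n_2\le p-2$,
and
$$
n_{i+1}-n_i=a\quad(\iota_i=0),\qquad n_{i+1}-n_i=p-1-a\quad(\iota_i=1).
$$
We use the same rule to define $n_i$ and $\iota_i$ for $i\le0$. Let
$U=(U_{ij})_{i,j\ge1}$ be the matrix of $U_p$ in the rescaled \emph{power
basis} $p^{n_i/2}z^{n_i}$, and let $U_{[c]}=(U_{ij})_{i,j\le c}$. Then $C$ is
the limit of $\det(1-\tau U_{[c]})$.

\begin{Lemma}[shape of $U$]\label{lem:shape}
There are $m\times m$ matrices $\xi_{\iota\iota'}$ of $\OO$-valued measures on
the set of $(\alpha,\beta,\gamma,\delta)\in\ZZ_p^3\times(1+p\ZZ_p)$ such that
\begin{equation}\label{eq:shape}
U_{ij}=p^{(n_i+n_j)/2}\sum_l\binom{s-l}{n_i-l}\binom{n_j}{l}
\int\delta^s\alpha^l\beta^{n_j-l}\gamma^{n_i-l}\,d\xi_{\iota_i\iota_j}.
\end{equation}
The matrix $U^*$ with entries
$U^*_{ij}=\binom s{n_i}\binom s{n_j}^{-1}(U_{ji})^{\top}$ has the same shape.
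\end{Lemma}

\begin{proof}
Expand $yv_j^{-1}$ in the basis of $H$, for each basis vector $y$. This writes
$U_p$ as an integral of the operators $f\mapsto f|g$ with $g\in I_1v_j$. Each
of them has the form
$$
f\longmapsto\delta^s(1+p\gamma z)^s
f\Bigl(\beta+\frac{p\alpha z}{1+p\gamma z}\Bigr),
$$
and expanding the image of $z^{n_j}$ gives \eqref{eq:shape}. The product
$\binom s{n_j}\binom{s-l}{n_i-l}\binom{n_j}l$ is symmetric in $i$ and $j$. So
$U^*$ is obtained by transposing the measures and exchanging $\beta$ with
$\gamma$.
\end{proof}

\subsection{Classical weights}\label{ssec:classical}

Let $s\ge0$ be an integer. By \eqref{eq:shape},
$v(U_{ij})\ge(n_i+n_j)/2$, and $U_{ij}=0$ if $n_j\le s<n_i$. The forms of degree
at most $s$ in $z$ are the \emph{classical} ones. They take values in
$\Sym^s\otimes\psi$, where $\psi=\varepsilon\cdot(1,\omega^{-s})$. Let $\psi'$
be $\psi$ with its two components exchanged. With $k_j=\sm011j$, the operators
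$$
(W\varphi)(y)=\varphi(y\Pi^{-1})|\Pi,\qquad
(\mathsf T\varphi)(y)=\sum_{j=0}^{p-1}\varphi(yk_j^{-1})|k_j,
$$
defined through $\Sym^s$, exchange the classical forms for $\psi$ and $\psi'$.
As $v_j=k_j\Pi$, we have $U_p=W\mathsf T$. The Atkin--Lehner operator $W$ sends
$z^n$ of type $\iota$ to a unit times $p^{s-n}z^{s-n}$ of type $1-\iota$. In
our basis it is $p^{s/2}$ times an antidiagonal matrix with entries in
$\GL_m(\OO)$. We use the quadratic relations of the Hecke algebra of
$\GL_2(\FF_p)$:
\begin{itemize}
\item if $\psi\ne\psi'$, then $\mathsf T^2=\pm p$;
\item if $\psi=\psi'$, then $\mathsf T=\pm(\Tr-1)$, where $\Tr$ is $p+1$ times
a projector onto the forms of level $K$.
\end{itemize}

The second case occurs exactly when $s\equiv n_1+n_2\pmod{p-1}$. We therefore
take as coordinate on $\DD$ the variable $x$ defined by
$$
s=s_x:=n_1+n_2+(p-1)(x-1).
$$
For an integer $t\ge1$ we have $s_t=n_i+n_{2t+1-i}$ for all $i$, and the
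classical indices at $x=t$ are $1,\dots,2t$. Put
$$
N_i=n_i+\iota_i,\qquad \theta_i=i+N_i,\qquad
\rho_i=pi-N_{i+1},\qquad h_i=\tfrac12(N_i-i).
$$
The increments of $h_i$ are alternately $a/2$ and $(p-3-a)/2$. Hence
\begin{equation}\label{eq:gaps}
h_{i+1}-h_i\ge\tfrac12,\qquad \theta_{i+1}-\theta_i\ge3.
\end{equation}
Since $N_{i+2}=N_i+p-1$, we also have
\begin{equation}\label{eq:mirror}
\theta_i+\rho_{2t+1-i}=(p+1)t+1.
\end{equation}

\begin{Lemma}[forms of level $K$]\label{lem:old}
At $x=t$ the rank of $\Tr$ is $md_t$, where $d_t=\#\{i\ge1:\theta_i\le t\}$.
\end{Lemma}

\begin{proof}
By projectivity, the rank is $m$ times the multiplicity of $\sigma$ in
$\Sym^{s_t}\otimes\psi$ modulo $p$. Filter by the powers of $z^p-z$
\cite{Glover}, and put $r=s_t-(p+1)n$. If $r\ge p$, the $n$th graded piece has
the constituents of the principal series attached to the character of $z^n$. If
$0\le r<p$, it is the irreducible twist of $\Sym^r$ in which $1$ has that
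character. So only the exponents $n=n_i$ contribute, and for them
$r=n_{i+1}-n_i+(p-1)(t-i-n_i)$. In type $0$ the piece contains $\sigma$ exactly
when $r\ge a$, and in type $1$ exactly when $r\ge p$. Both conditions read
$t\ge\theta_i$.
\end{proof}

For each $t\ge1$ define a constant matrix $\Omega$ as follows. On the classical
block $i,j\le2t$ it is $\pm W$, with the sign that gives $U(t)=\Omega(1-\Tr)$.
Elsewhere $\Omega_{ij}=U_{ij}(t)$. Then:
\begin{itemize}
\item[(a)] $\Omega_{ij}=0$ if $i+j\le2t$, and $v(\Omega_{ij})\ge(n_i+n_j)/2$
always;
\item[(b)] the classical block of $p^{-s_t/2}\Omega$ is antidiagonal, with
entries in $\GL_m(\OO)$;
\item[(c)] $U(t)-\Omega$ has rank $md_t$, and the classical block of $U(t)$ is
invertible.
\end{itemize}
The matrix $U^*$ has the same three properties, because
$\binom{s_t}{n_i}=\binom{s_t}{n_{2t+1-i}}\ne0$ for $i\le2t$.

\subsection{The ghost coefficients as products}

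In \eqref{eq:ghost} the weight $x=t$ has the exponent
$\mu_c(t)=\max(0,\min(c-d_t,\,2t-d_t-c))$, and $w-w_k\doteq p(x-t)$. The
difference $\mu_i(t)-\mu_{i-1}(t)$ is $1$ when $d_t<i\le t$, that is, when
$i\le t<\theta_i$. It is $-1$ when $t<i\le2t-d_t$, which by \eqref{eq:mirror}
means $\rho_i\le pt<pi$. Otherwise it is $0$. Hence
$g_c\doteq\Delta_1\cdots\Delta_c$, with
\begin{equation}\label{eq:Delta}
\Delta_i(x)=p^{N_i}\,\frac{(x-\theta_i+1)_{N_i}}{(px-pi+1)_{N_{i+1}}}.
\end{equation}
All zeros and poles of $\Delta_i$ in $\DD$ are simple, and
\begin{equation}\label{eq:ratio}
\frac{\Delta_{i+1}}{\Delta_i}\doteq\frac{p^{2(h_{i+1}-h_i)}}{(x-i)^2}
\prod_{\theta_i\le y<\theta_{i+1}}(x-y)
\prod_{\rho_i\le y<\rho_{i+1}}(px-y).
\end{equation}
In particular $v_0(\Delta_{i+1}/\Delta_i)\ge1$.

Put $q_i=\lfloor n_i/p\rfloor$. Let $e_i=1+q_i-q_{i+1}$ if $\iota_i=1$, and
$e_i=0$ if $\iota_i=0$. Then $e_i\in\{0,1\}$, $e_0=0$, and no two consecutive
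$e_i$ equal $1$. Checking the two types separately gives
\begin{equation}\label{eq:degree}
\deg g_i-\deg g_{i-1}=N_i-\lfloor N_{i+1}/p\rfloor=n_i-q_i+e_i-e_{i-1}.
\end{equation}

\begin{Example}
For $p=5$, $a=1$, $n_1=0$ and $\iota_1=0$ we have $N_i=2i-2$ and $k=4t-1$. Thus
$g_1=1$, $g_2=(w-w_7)(w-w_{11})$ and
$g_3=(w-w_{11})^2(w-w_{15})(w-w_{19})(w-w_{23})$.
\end{Example}

\begin{Lemma}[ghost duality]\label{lem:duality}
Let $d_t<l\le t$, $j=2t+1-l$ and $u=t-l$. For $l\le i\le j$ let $\nu'_i$ be the
valuation of the leading Laurent coefficient of $\Delta_i$ at $x=t$, and put
$\kappa=\kappa(l,t)=s_t/2-\nu'_l$.
\begin{enumerate}
\item[\rm(i)] We have $\nu'_i+\nu'_{2t+1-i}=s_t$, and
$$
\kappa=h_j-h_l+\sum_{\theta_l\le y<\theta_j}v(y-t)-2v(u!)
\ \ge\ \frac{j-l}2+\max_{\theta_l\le y<\theta_j}v(y-t).
$$
\item[\rm(ii)] Let $x_0\in\DD\setminus\ZZ$, $r=v(x_0-t)$ and
$\nu_i=v(\Delta_i(x_0))$. If $r\ge\kappa$, the mean of $\nu_l,\dots,\nu_j$
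equals $\nu_l+\kappa-r=\nu_j-\kappa+r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) Here $N_t\ge1$, and \eqref{eq:Delta} gives
\begin{equation}\label{eq:centre}
\lim_{x\to t}\Delta_t\Delta_{t+1}=\pm p^{N_t+N_{t+1}-1}/(p-1)!
=\pm p^{s_t}/(p-1)!\,.
\end{equation}
Evaluate \eqref{eq:ratio} at $x=t$. By \eqref{eq:mirror}, the substitution
$y\mapsto(p+1)t-y$ matches the factors of the first product for $i$, up to
sign, with those of the second product for $2t-i$. So the increments
$\nu'_{i+1}-\nu'_i$, $l\le i<j$, form a palindrome. With \eqref{eq:centre} this
proves the first identity, and hence $2\kappa=\nu'_j-\nu'_l$. Summing the
increments gives the formula for $\kappa$.

The range of $y$ has at least $3(2u+1)$ elements. After any one is removed,
$2u$ consecutive integers remain, and they contribute at least
$v((2u)!)\ge2v(u!)$. This proves the inequality.

(ii) By (i), each linear factor of \eqref{eq:ratio} with $l\le i<j$, other than
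$x-t$, has valuation less than $r$ at $t$. It therefore has the same valuation
at $x_0$. So the increments of $\nu_i$ are those of $\nu'_i$, except that the
middle one is lowered by $2r$. They still form a palindrome, so the mean is
$(\nu_l+\nu_j)/2$, and $\nu_j-\nu_l=2\kappa-2r$.
\end{proof}

\section{The biorthogonal reduction at a cut}\label{sec:cut}

A \emph{cut} is an integer $c\ge0$. It splits a matrix $M$ into four parts
$M^{--},M^{-+},M^{+-},M^{++}$, where $-$ stands for the indices $\le c$ and $+$
for the others. If $\det U_{[c]}\ne0$, put
$$
P=(U^{--})^{-1},\qquad X=U^{+-}P,\qquad X'=PU^{-+},\qquad
S=U^{++}-U^{+-}PU^{-+}.
$$
For every truncation of $U$ of order at least $mc$, block multiplication gives
\begin{equation}\label{eq:pivot}
\det(1-\tau U)=\det(-\tau U_{[c]})\,
\det\begin{pmatrix}1-\tau^{-1}P&-X'\\X&1-\tau S\end{pmatrix}.
\end{equation}
If no leading minor $\det U_{[c]}$ vanishes identically, then $U=A\Lambda B$
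with $A$ lower unitriangular, $\Lambda=\diag(\Lambda_l)$ and $B$ upper
unitriangular, and
\begin{equation}\label{eq:LDU}
\begin{aligned}
P(i,j)&=\sum_{l\le c}(B^{-1})_{il}\Lambda_l^{-1}(A^{-1})_{lj},&
X'(i,j)&=\sum_{l\le c}(B^{-1})_{il}B_{lj},\\
X(i,j)&=\sum_{l\le c}A_{il}(A^{-1})_{lj},&
S(i,j)&=\sum_{l>c}A_{il}\Lambda_lB_{lj}.
\end{aligned}
\end{equation}
In particular $B_{cj}=X'(c,j)$, $\Lambda_c^{-1}=P(c,c)$ and
$\Lambda_{c+1}=S(c+1,c+1)$.

Call the cut $c$ \emph{good} if
$\det U_{[c]}\doteq(\Delta_1\cdots\Delta_c)^m$. We shall see in
Section~\ref{sec:minors} that every cut is good. This section uses only
(a)--(c), so it applies to $U^*$ as well.

\begin{Lemma}[reflection]\label{lem:reflect}
Let $c$ be good. Then $P,X,X',S$ have at most simple poles in $\DD$, and only
at integers $t$ with $\mu_c(t)>0$. Let $f$ be a scalar function, regular at
$t$, with $f(t)=1$.
\begin{enumerate}
\item[\rm(i)] Let $d_t\le c\le t$ and $\Omega_f=f\Omega$. Then
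$X-\Omega_f^{+-}P$ and $X'-P\Omega_f^{-+}$ are regular at $t$, and
$$
S-\Omega_f^{++}+X\Omega_f^{-+}+\Omega_f^{+-}X'-\Omega_f^{+-}P\Omega_f^{-+}
$$
vanishes at $t$.
\item[\rm(ii)] Let $t\le c\le2t-d_t$. Let $\Xi$ be $f$ times the inverse of the
classical block of $\Omega$, extended by zero. Then $X+S\Xi^{+-}$ and
$X'+\Xi^{-+}S$ are regular at $t$, and
$$
P-\Xi^{--}-X'\Xi^{+-}-\Xi^{-+}X-\Xi^{-+}S\Xi^{+-}
$$
vanishes at $t$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Put $R=U(t)-\Omega$. For $c\le2t$ the rank of $\Omega^{--}$ is
$m\max(0,2c-2t)$. By (c), the nullity of $U_{[c]}(t)$ is then at least
$m\mu_c(t)$. The determinant vanishes to exactly this order. So the nullity
equals $m\mu_c(t)$, and the Smith normal form at $t$ shows that $P$ has at most
a simple pole.

(i) Here $\Omega^{--}=0$, so $R^{--}=U^{--}(t)$ has rank $md_t$, the rank of
$R$. Hence there are constant matrices $J,J'$ with $R^{-+}=R^{--}J$,
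$R^{+-}=J'R^{--}$ and $R^{++}=J'R^{--}J$. Up to terms divisible by $x-t$,
$$
U^{-+}-\Omega_f^{-+}\equiv U^{--}J,\qquad
U^{+-}-\Omega_f^{+-}\equiv J'U^{--},\qquad
U^{++}-\Omega_f^{++}\equiv J'U^{--}J.
$$
Since $(x-t)P$ is regular, the first two assertions follow. The third
expression equals
$U^{++}-\Omega_f^{++}-(U^{+-}-\Omega_f^{+-})P(U^{-+}-\Omega_f^{-+})$, which is
divisible by $x-t$ for the same reason.

(ii) Restrict first to the classical indices, and let $V$ be the inverse of $U$
there. It is regular at $t$, the matrix $V(t)-\Xi(t)=-V(t)R\,\Xi(t)$ has rank
$md_t$, and $\Xi^{++}=0$. Block inversion gives
$$
S=(V^{++})^{-1},\quad X=-SV^{+-},\quad X'=-V^{-+}S,\quad
P=V^{--}-V^{-+}SV^{+-}.
$$
The matrices $V^{++}(t)$ and $U^{--}(t)$ have the same nullity, so $V^{++}(t)$
has rank $md_t$. The argument of (i), applied to $V$ with $-$ and $+$
exchanged, now proves the three assertions on the classical indices.

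It follows that $P-\Xi^{-+}X=V^{--}+(X'+\Xi^{-+}S)V^{+-}$ is regular.
Multiplying on the right by the whole of $U^{-+}$ shows that $X'+\Xi^{-+}S$ is
regular in every column. The rows of $X+S\Xi^{+-}$ are treated in the same way.
\end{proof}

We normalise the two diagonal parts by $\hat S=S/\Delta_{c+1}$ and
$\hat P=\Delta_cP$.

\begin{Corollary}[location of the poles]\label{cor:poles}
Let $c$ be good. The entries of $X$ and $X'$ have simple poles, and those of
$\hat S$ and $\hat P$ have poles of order at most $2$. They can occur only at
integers $t$ in the following ranges:
$$
\begin{array}{ll@{\qquad}ll}
X(i,j):&j+c\le2t\le i+c-1,&
\hat S(i,j):&d_t\le c<t,\quad 2t\le i+j-1,\\[2pt]
X'(i,j):&i+c\le2t\le j+c-1,&
\hat P(i,j):&t<c\le2t-d_t,\quad 2t\ge i+j-1.
\end{array}
$$
\end{Corollary}

\begin{proof}
A pole of $S$ at $t\le c$ is cancelled by the pole of $\Delta_{c+1}$, and a
pole of $P$ at $t\ge c$ by the zero of $\Delta_c$. So the poles of $\hat S$ lie
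at zeros of $\Delta_{c+1}$, and those of $\hat P$ at poles of $\Delta_c$.
Outside the stated ranges, (a) and (b) show that all terms involving $\Omega_f$
or $\Xi$ in Lemma~\ref{lem:reflect} are zero in position $(i,j)$.
\end{proof}

\section{The leading minors}\label{sec:minors}

Theorem~\ref{thm:minors} follows from a statement about the diagonal factors.

\begin{Theorem}\label{thm:Theta}
For every $c\ge1$ we have $\Lambda_c=\Delta_c\Theta_c$, where $\Theta_c$ lies in
$\GL_m(\OO\langle x\rangle)$ and is constant modulo $p$. In particular every
cut is good.
\end{Theorem}

The proof is the divisor method. Corollary~\ref{cor:poles} supplies the zeros,
Lemma~\ref{lem:degree} the degree, and a classical weight the constant.

\subsection{The degree bound}

We need degrees modulo $p$ and modulo $p^2$. Let $\cA$ be the $p$-adic
completion of $\OO((1/x))$. It is a discrete valuation ring containing
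$\OO\langle x\rangle$, and its valuation extends $v_0$. Consider its subrings
$$
\cR=\OO[[1/x]]+px\,\OO[[1/x]]+p^2\cA\ \subset\ \cR_1=\OO[[1/x]]+p\cA .
$$
In either ring, an element is a unit exactly when its coefficient of $x^0$ is a
unit. For a function $F$ analytic on $\DD$,
\begin{equation}\label{eq:count}
\begin{aligned}
F\in\cR_1&\ \Longrightarrow\ F\in\OO+p\OO\langle x\rangle,\\
xF\in\cR_1&\ \Longrightarrow\ F\in p\OO\langle x\rangle,\\
xF\in\cR&\ \Longrightarrow\ F\in p\OO+p^2\OO\langle x\rangle .
\end{aligned}
\end{equation}
By \eqref{eq:Delta} and \eqref{eq:degree},
$\Delta_i\in(px)^{n_i-q_i+e_i-e_{i-1}}\,\cR^\times$.

Let $U^\flat$ be the matrix of $U_p$ in the basis $z^{n_i}/n_i!$. Let
$\lambda=\sum_{r\ge0}Z^{p^r}/p^r$ be the logarithm of the Artin--Hasse series,
and let $Y_{ij}$ be the coefficient of $Z^{n_j}$ in $\lambda^{n_i}$, viewed as
a scalar block. Since $\lambda/Z\in\ZZ_p[[Z^{p-1}/p]]$, the matrix $Y$ is upper
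unitriangular, and
\begin{equation}\label{eq:Y}
Y_{ij}=0\ \text{ if $j-i$ is odd},\qquad v(Y_{ij})\ge-(j-i)/2 .
\end{equation}

\begin{Lemma}[dilated degree pattern]\label{lem:degree}
We have $(U^\flat Y)_{ij}=(px)^{n_i-q_j}\,\hat U_{ij}$, where $\hat U$ has
coefficients in $\cR$.
\end{Lemma}

\begin{proof}
Summing \eqref{eq:shape} against $Y$ gives
$$
(U^\flat Y)_{ij}=p^{n_i}\sum_l\binom{n_i}l[s-l]_{n_i-l}
\int\delta^s\alpha^l\gamma^{n_i-l}\,b_l\,d\xi_{\iota_i\iota_j},
$$
where $b_l$ is the coefficient of $Z^{n_j}$ in $\lambda^le^{\beta\lambda}$.
Here $\delta^s\in\cR$ and $e^{\beta\lambda}\in\ZZ_p[[Z]]$. A term of
$\lambda^l$ has degree $\sum p^{r_k}$ and denominator $p^{\sum r_k}$, where
$k=1,\dots,l$. If its degree is at most $n_j$, then
$\sum_{r_k\ge1}p^{r_k-1}\le q_j$. So $\sum r_k\le\min(l,q_j)$ if all
$r_k\le1$, and $\sum r_k\le q_j-(p-2)$ otherwise. Thus $p^{q_j}b_l$ is
integral, is divisible by $p$ when $l<q_j$, and is divisible by $p^2$ when
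$l<q_j-1$. Since $[s-l]_{n_i-l}$ has degree $n_i-l$ in $x$, the lemma follows.
\end{proof}

\subsection{Proof of the product formula}

\begin{proof}[Proof of Theorem~\ref{thm:Theta}]
We use induction on $c$, for all characters $\varepsilon$ at once. The cuts
below $c$ are good, so $\Lambda_c$ and $\Theta_c=\Lambda_c/\Delta_c$ are
defined.

\textit{Step 1: the zeros.}
At the cut $c-1$ we have $\Theta_c=\hat S(c,c)$. By Corollary~\ref{cor:poles}
it has no pole in $\DD$.

\textit{Step 2: the degree.}
Diagonal conjugation and right multiplication by $Y$ do not change $\Lambda_i$.
So the $i$th diagonal factor of $\hat U$ is
\begin{equation}\label{eq:hatLambda}
\hat\Lambda_i=(px)^{e_i-e_{i-1}}\Theta_i\quad\text{up to a factor in }\cR^\times.
\end{equation}
If $b<c$ and $e_b=0$, then $\det\hat U_{[b]}$ lies in $\cR$ and is a unit of
$\cR_1$. It is therefore a unit of $\cR$, and the Schur complement of
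$\hat U_{[b]}$ in $\hat U$ has coefficients in $\cR$. There are three cases.
\begin{itemize}
\item If $e_{c-1}=e_c=0$, then $\Theta_c$ has coefficients in $\cR$.
\item If $e_c=1$, then $e_{c-1}=0$, and $px\Theta_c$ has coefficients in $\cR$.
\item If $e_{c-1}=1$, then $e_{c-2}=e_c=0$. Take $b=c-2$. We get
$\hat\Lambda_c=M_4-M_3\hat\Lambda_{c-1}^{-1}M_2$ with $M_2,M_3,M_4$ over $\cR$,
and $\hat\Lambda_{c-1}\in px\GL_m(\cR_1)$. So $px\hat\Lambda_c$, and with it
$\Theta_c$, has coefficients in $\cR_1$.
\end{itemize}
In each case \eqref{eq:count} shows that $\Theta_c$ is integral and constant
modulo $p$.

\textit{Step 3: the constant.}
It remains to find one point of $\DD$ where $\det\Theta_c$ is a unit.

Let $c=1$, and take $s=n_1$. The classical forms have the single index $1$, and
$\psi\ne\psi'$ because $n_2\not\equiv0\pmod{p-1}$. The forms for $\psi'$ belong
to another character $\varepsilon'$, whose first exponent is $0$ and has type
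$1-\iota_1$. Mark its data with a prime. From $U_p=W\mathsf T$ and
$\mathsf T^2=\pm p$,
$$
v(\det\Lambda_1)+v(\det\Lambda'_1)=m(s+1)=m(N_1+N'_1).
$$
As $N_2\le p-1$, we have $v(\Delta_1)\ge N_1$ on $\DD$, and likewise
$v(\Delta_1')\ge N_1'$. Both $\Theta_1$ and $\Theta'_1$ are integral by Step~2.
So both have unit determinant at this weight.

Let $c\ge2$ and $t=c-1$, and suppose that $N_t\ge1$. Then $d_t\le t-1$. Apply
Lemma~\ref{lem:reflect}(i) at the cut $t-1$. As $x\to t$, the part of $S$ with
indices $t,t+1$ tends to the same part of $\Omega$. Hence
$\det\Lambda_t\det\Lambda_{t+1}$ tends to a number of valuation $ms_t$. By
\eqref{eq:centre}, $\det\Theta_c(t)$ is a unit.

The only case left is $c=2$ and $N_1=0$. Then $s_1=a$ and $d_1=1$. The
determinant of $U_{[2]}(1)=\Omega(1-\Tr)$ has valuation $m(a+1)$, and
$v(\Delta_1(1)\Delta_2(1))=a+1$ by \eqref{eq:Delta}. So $\det\Theta_2(1)$ is a
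unit.
\end{proof}

The diagonal factors of $U^*$ are the transposes of those of $U$. So
Theorem~\ref{thm:Theta} holds for $U^*$ too.

\section{The triangular factors}\label{sec:factors}

\begin{Proposition}\label{prop:AB}
For $j\ge l$, the entries $A_{jl}$, $B_{lj}$, $(A^{-1})_{jl}$ and
$(B^{-1})_{lj}$ have Gauss valuation at least $(j-l)/2$.
\end{Proposition}

We bound $B$ by a second use of the divisor method, and deduce the bound for
$A$ from $U^*$. Let $B^\flat$ be the upper triangular factor of $U^\flat$, so
that
\begin{equation}\label{eq:Bflat}
B_{lj}=p^{(n_j-n_l)/2}\,\frac{n_j!}{n_l!}\,B^\flat_{lj}.
\end{equation}
Let $\eta(l,j)$ be the number of indices of type $1$ in $[l,j-1]$. Then
$(n_j-n_l)/2-\eta(l,j)=h_j-h_l$.

\begin{Lemma}[the upper factor]\label{lem:B}
We have $v_0(B^\flat_{lj})\ge-\eta(l,j)$, both for $U$ and for $U^*$.
\end{Lemma}

\begin{proof}
The argument is the same for the two matrices. Fix $l$, use induction on $j>l$,
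and write $\eta=\eta(l,j)$. By \eqref{eq:Y} and the induction hypothesis,
$$
B^\flat_{lj}\equiv(B^\flat Y)_{lj}\pmod{p^{-\eta}\cA}.
$$
Now $B^\flat Y$ is the upper factor of $U^\flat Y$. So
$(B^\flat Y)_{lj}=(px)^{q_l-q_j}\hat B_{lj}$, where $\hat B$ is the upper
factor of $\hat U$. If $e_l=0$, then $\hat U_{[l]}$ is invertible over $\cR$,
and $\hat B_{lj}$ has coefficients in $\cR$. If $e_l=1$, then $\hat B_{lj}$ is
$\hat\Lambda_l^{-1}$ times an entry of the Schur complement of
$\hat U_{[l-1]}$, so it has coefficients in $(px)^{-1}\cR_1$. In both cases
$(B^\flat Y)_{lj}$ has coefficients in
$$
(px)^{-\eta'}\cR_1,\qquad \eta'=q_j-q_l+e_l .
$$
If $\eta'\le\eta$ we are done. Since $q_{i+2}\le q_i+1$, and $q_{l+1}=q_l$ when
$e_l=1$, the only other possibility is $\eta'=\eta+1$, in one of two cases:
$$
\text{(A)}\quad j=l+2u,\ \ \eta=u;\qquad\qquad
\text{(B)}\quad j=l+2u+1,\ \ \iota_l=0,\ \ \eta=u .
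$$
Apply Corollary~\ref{cor:poles} to $B_{lj}=X'(l,j)$ at the cut $l$. It shows
that
$$
F=p^{u+1}B^\flat_{lj}\prod_{l\le t\le(l+j-1)/2}(x-t)
$$
is analytic on $\DD$. We must prove that $p$ divides $F$.

In case (A) the product has $u$ factors, so $xF$ has coefficients in $\cR_1$,
and \eqref{eq:count} applies.

In case (B) it has $u+1$ factors, so $F$ is integral and constant modulo $p$.
We evaluate it at $t=l+u$. If $d_t\ge l$, then $B_{lj}$ has no pole at $t$, and
$F(t)=0$. Otherwise Lemma~\ref{lem:reflect}(i) shows that
$B_{lj}-\Lambda_l^{-1}\Omega_{lj}$ is regular at $t$. So the residue of
$B_{lj}$ has valuation at least $\kappa(l,t)$. In Lemma~\ref{lem:duality}(i)
the numbers $y-t$ run from $n_l-u$ to $n_j+u+1$. With \eqref{eq:Bflat} this
gives
$$
v(F(t))\ \ge\ 1+\sum_{n=n_l-u}^{n_j+u+1}v(n)-v(u!)-v(n_j!/n_l!)\ \ge\ 1,
$$
because the range of $n$ contains $(n_l,n_j]$ and $u$ further consecutive
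integers.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:AB}]
By Lemma~\ref{lem:B} and \eqref{eq:Bflat}, both $B_{lj}$ and the entry
$B^*_{lj}$ of the upper factor of $U^*$ have Gauss valuation at least
$h_j-h_l+v(n_j!/n_l!)$. The definition of $U^*$ gives
$$
A_{jl}=\binom s{n_j}\binom s{n_l}^{-1}(B^*_{lj})^\top,
$$
and the scalar has Gauss valuation $-v(n_j!/n_l!)$. So $A_{jl}$ and $B_{lj}$
have valuation at least $h_j-h_l\ge(j-l)/2$. This bound is additive in the
indices, so it passes to the inverses.
\end{proof}

\section{The slopes}\label{sec:slopes}

By \eqref{eq:pivot}, it suffices to show that the four matrices of the
reduction are small when the cut is a vertex of the ghost polygon.

\begin{Proposition}\label{prop:small}
Let $x_0\in\DD\setminus\ZZ$ and $\nu_i=v(\Delta_i(x_0))$. Let $c\ge0$ and
$\nu\in\mathbb R$ satisfy
\begin{equation}\label{eq:vertex}
\frac{\nu_{c+1}+\dots+\nu_b}{b-c}>\nu\quad(b>c),\qquad
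\frac{\nu_b+\dots+\nu_c}{c-b+1}<\nu\quad(1\le b\le c).
\end{equation}
Then at $x_0$ every entry of $S$ has valuation $>\nu$, every entry of $P$ has
valuation $>-\nu$, and every entry of $X$ and $X'$ has valuation $>0$.
\end{Proposition}

\begin{proof}
We use induction on the distance
$$
\ell=\ell(i,j)=|i-c-\tfrac12|+|j-c-\tfrac12|
$$
of the position $(i,j)$ from the cut. Let $Z$ be the entry of
$\hat S,\hat P,X$ or $X'$ in this position. It is enough to show
$v(Z(x_0))\ge0$ for $\hat S$ and $\hat P$, since $\nu_c<\nu<\nu_{c+1}$. Put
$Q=\Delta_{c+1}/\Delta_c$ when $c\ge1$. Its only possible pole is at $c$, of
order at most $2$, and $v_0(Q)\ge1$.

\textit{Step 1: removing the nearest pole suffices.}
By \eqref{eq:LDU}, Theorem~\ref{thm:Theta} and Proposition~\ref{prop:AB},
\begin{equation}\label{eq:gauss}
v_0(Z)\ge\frac{\ell-1}2\ \text{ for }\hat S,\hat P,\qquad
v_0(Z)\ge\frac\ell2\ \text{ for }X,X'.
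\end{equation}
By Corollary~\ref{cor:poles}, the poles of $Z$ have order at most $2$ and lie
at integers of $[c-L,c+L]$, where $L=\lfloor\ell/2\rfloor$. Call a function
\emph{controlled} if it has this property and obeys the bound \eqref{eq:gauss}
for the position $(i,j)$.

Choose an integer $t\in[c-L,c+L]$ that maximises $r=v(x_0-t)$. For the other
integers $t'$ of this interval, $v(x_0-t')\le v(t-t')$. Hence
$$
2\sum_{t'\ne t}v(x_0-t')\le2v((2L)!)\le\frac{2(\ell-1)}{p-1}\le\frac{\ell-1}2 .
$$
If $E$ is controlled and regular at $t$, then $E\prod_{t'\ne t}(x-t')^2$ is
analytic on $\DD$, and so
\begin{equation}\label{eq:error}
v(E(x_0))\ge0\ \text{ in the cases }\hat S,\hat P,\qquad
v(E(x_0))\ge\tfrac12\ \text{ in the cases }X,X'.
\end{equation}
If $Z$ is regular at $t$, this finishes the induction step. Suppose from now on
that $Z$ has a pole at $t$.

\textit{Step 2: a pole with $t>c$.}
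Then $d_t\le c$, and $\Delta_{c+1}$ has a simple zero at $t$, with derivative
$D$ say. Take $f=\Delta_{c+1}/(D(x-t))$ in Lemma~\ref{lem:reflect}(i), and put
$\Gamma=\Omega_f/\Delta_{c+1}=\Omega/(D(x-t))$. Let $E$ be the entry $(i,j)$ of
the appropriate one of
$$
X-Q\Gamma^{+-}\hat P,\qquad X'-Q\hat P\Gamma^{-+},\qquad
\hat S-\Gamma^{++}+X\Gamma^{-+}+\Gamma^{+-}X'-Q\Gamma^{+-}\hat P\Gamma^{-+}.
$$
By that lemma, $E$ is regular at $t$. By (a), $\Gamma_{kl}=0$ unless
$k+l\ge2t+1$. So the entries of $\hat P,X,X'$ that occur in $E-Z$ have distance
less than $\ell$. Write $\kappa=\kappa(c+1,t)$. By (a) and
Lemma~\ref{lem:duality}(i),
$$
v_0(\Gamma_{kl})\ge\kappa+\frac{n_k+n_l-s_t}2
\ge\frac{2t-2c-1}2+\frac{k+l-2t-1}2=\frac{k+l-2c-2}2 .
$$
Adding this to \eqref{eq:gauss} and to $v_0(Q)\ge1$, we see that every term of
$E$ satisfies the bound for $(i,j)$. Thus $E$ is controlled, and
\eqref{eq:error} holds.

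At $x_0$ the entries of $\Omega_f$ have valuation at least
$\nu_{c+1}+\kappa-r$. This exceeds $\nu$. Indeed, if $r\le\kappa$ it is at
least $\nu_{c+1}$. If $r>\kappa$ it is the mean of
$\nu_{c+1},\dots,\nu_{2t-c}$, by Lemma~\ref{lem:duality}(ii). Now $X(i,j)$,
$X'(i,j)$ and $S(i,j)$ are the entries $(i,j)$ of
$$
E+\Omega_f^{+-}P,\qquad E+P\Omega_f^{-+},\qquad
\Delta_{c+1}E+\Omega_f^{++}-X\Omega_f^{-+}-\Omega_f^{+-}X'
+\Omega_f^{+-}P\Omega_f^{-+}
$$
respectively. The induction hypothesis gives the required inequality for every
term.

\textit{Step 3: a pole with $t<c$.}
Then $c\le2t-d_t$, and $\Delta_c$ has a simple pole at $t$, with residue $D$
say. Take $f=D/((x-t)\Delta_c)$ in Lemma~\ref{lem:reflect}(ii), and put
$\Gamma=\Delta_c\Xi$. The entry $E$ of the appropriate one of
$$
X+Q\hat S\Gamma^{+-},\qquad X'+Q\Gamma^{-+}\hat S,\qquad
\hat P-\Gamma^{--}-X'\Gamma^{+-}-\Gamma^{-+}X-Q\Gamma^{-+}\hat S\Gamma^{+-}
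$$
is regular at $t$. Here $\Gamma_{kl}=0$ unless $k+l=2t+1$, so the entries
occurring in $E-Z$ again have distance less than $\ell$. With
$\kappa=\kappa(2t+1-c,t)$, Lemma~\ref{lem:duality}(i) gives
$v_0(\Gamma_{kl})\ge\kappa\ge(2c-k-l)/2$. So $E$ is controlled.

At $x_0$ the entries of $\Xi$ have valuation at least $-(\nu_c-\kappa+r)$. The
number in parentheses is at most $\nu_c$ if $r\le\kappa$, and is the mean of
$\nu_{2t+1-c},\dots,\nu_c$ if $r>\kappa$. So this valuation exceeds $-\nu$. We
conclude as in Step~2, by solving for $X(i,j)$, $X'(i,j)$ or $P(i,j)$.

\textit{Step 4: a pole with $t=c$.}
Only $X$ and $X'$ can have this pole. We treat $X$; the proof for $X'$ is the
same. Here $\Delta_c$ has a simple zero at $c$, with derivative $D$ say. Put
$\Gamma=\Omega/(D(x-c))$ and $\kappa=\kappa(c,c)$. By
Lemma~\ref{lem:reflect}(i), the entry $E$ of $X-\Gamma^{+-}\hat P$ is regular
at $c$. We have $\Gamma_{kl}=0$ unless $k+l\ge2c+1$, and
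$v_0(\Gamma_{kl})\ge(k+l-2c)/2$. So $E$ is controlled.

The entries of $\hat P$ that occur have distance at most $\ell$ and are regular
at $c$. By Step~1 they have valuation $\ge0$ at $x_0$. The entries of $\Gamma$
have valuation at least $\kappa-r$ there. If $r\ge\kappa$,
Lemma~\ref{lem:duality}(ii) would give $\nu_{c+1}-\nu_c=2(\kappa-r)\le0$,
contrary to \eqref{eq:vertex}. So $\kappa-r>0$, and $v(X(i,j))>0$ at $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $C=\sum_na_n\tau^n$.

\textit{The disc $v(w)\ge1$.}
Let $x_0\in\DD\setminus\ZZ$, and choose $\tau$ such that $\nu=-v(\tau)$ is not
a slope of $G$ at $x_0$. A single index $c$ then minimises $v(g_c\tau^c)$, and
it satisfies \eqref{eq:vertex}. By Proposition~\ref{prop:small}, the last
determinant in \eqref{eq:pivot} is congruent to $1$ modulo the maximal ideal,
for every truncation. Passing to the limit,
\begin{equation}\label{eq:final}
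v\Bigl(\frac{C(x_0,\tau)}{\det(-\tau U_{[c]}(x_0))}-1\Bigr)>0 .
\end{equation}
By Theorem~\ref{thm:minors}, it follows that
$$
\min_n\bigl(v(a_n)-n\nu\bigr)=m\min_c\bigl(v(g_c)-c\nu\bigr)
$$
at $x_0$ for a dense set of $\nu$, and hence for all $\nu$. For fixed $\nu$
both sides are locally constant in $x_0$, so the equality also holds for
$x_0\in\ZZ$. These functions of $\nu$ determine the two Newton polygons.

\textit{The annulus $0<v(w)<1$.}
Here $v(g_c(w))=D_c\,v(w)$, where $D_c=\deg g_c$. The sequence $D_c$ is
strictly convex, because $v_0(\Delta_{i+1}/\Delta_i)\ge1$. Let $y_n$ be the
piecewise linear function with $y_{mc}=mD_c$, and write
$a_n=\sum_jb_{nj}w^j$ with $b_{nj}\in\OO$.

Apply the first part at points $x_0$ whose residue is not in $\FF_p$. There
$v(g_c)=D_c$, so every $c$ is a vertex. We obtain $v_0(a_n)\ge y_n$, that is,
$v(b_{nj})\ge y_n-j$. Moreover \eqref{eq:final} shows that $p^{-mD_c}a_{mc}$
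and $\pm p^{-mD_c}\det U_{[c]}$ have the same reduction. By
Theorem~\ref{thm:Theta} this is a polynomial of degree exactly $mD_c$. So
$b_{mc,\,mD_c}$ is a unit. For $0<v(w)<1$ we conclude that
$v(a_n(w))\ge y_n\,v(w)$, with equality when $m$ divides $n$. This is the
Newton polygon of $G^m$.
\end{proof}

\section{Concluding remarks}\label{sec:concl}

\begin{Remark}[modular forms]
Let $\bar r$ be an absolutely irreducible modular Galois representation modulo
$p$. Suppose that its restriction to a decomposition group at $p$ is a
non-split extension with Serre weight $\sigma$ as in
Definition~\ref{def:module}. The $\bar r$-part of the completed homology of the
modular curves of tame level $N$, with a fixed sign under complex conjugation,
is a module of type $\sigma$. Its series $C$ is the Fredholm series of $U_p$ on
the overconvergent cusp forms attached to $\bar r$ (see \cite{LTXZ1,LTXZ2}).
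Since Theorem~\ref{thm:main} allows any multiplicity, it gives all the slopes
of these forms, for every $p\ge5$ and every $N$ prime to $p$.
\end{Remark}

\begin{Remark}[where the hypotheses enter]
The condition $1\le a\le p-4$ gives \eqref{eq:gaps}, hence a gain of at least
$\frac12$ for each unit of distance from the cut. The poles other than the
nearest one cost at most $2/(p-1)$ for each unit. The two rates agree at $p=5$,
so the estimates as they stand do not reach $p=3$.
\end{Remark}

We have not treated the following two cases.

\begin{Problem}
When the local representation is split, $H$ involves two Serre weights. For
$p\ge11$ and $2\le a\le p-5$ this case is deduced in \cite{LTXZ2} from the
local theorem, by way of trianguline varieties. Can the reduction of
Section~\ref{sec:cut} be applied to such a module directly?
\end{Problem}

\begin{Problem}
For $a=p-3$ every second increment of $h_i$ is zero, and \eqref{eq:gauss} is no
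longer available. Does Theorem~\ref{thm:main} still hold for this value of $a$?
\end{Problem}

\end{document}
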